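\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\lra}[1]{\langle #1\rangle}

\begin{document}

\title[Sharp nonuniqueness for the Boltzmann equation]{Sharp nonuniqueness for the hard-sphere Boltzmann equation in one space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

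\begin{abstract}
We show that solutions of the hard-sphere Boltzmann equation in one space dimension are not unique, even when they satisfy the local conservation laws and the entropy inequality and their Gaussian-weighted density belongs to $L_t^\infty L_x^p$ for every $p<\infty$. Uniqueness holds for $p=\infty$, so the result is sharp in this scale. The data with a continuum of such solutions are dense, and near a Maxwellian the solutions are global. The proof uses the loss term to carry a perturbation along chains of thin colliding slabs. A dispersive bilinear estimate for the gain term then allows us to compute how the scattered particles pass it, amplified, from one chain to the next.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the Cauchy problem for a gas of hard spheres with plane symmetry,
\begin{equation}\label{eq:B}
\left\{
\begin{aligned}
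(\partial_t+v_1\partial_x)f&=Q^+(f,f)-Q^-(f,f),\\
f(0,x,v)&=f^{\ini}(x,v),
\end{aligned}
\right.
\end{equation}
where $f\geq0$, $x\in\T=\R/\mathbb{Z}$ and $v\in\R^3$. With $d\sigma$ the uniform probability measure on $\mathbb{S}^2$, the gain and loss terms are
\begin{align*}
Q^+(f,g)(v)&=\int_{\R^3}\int_{\mathbb{S}^2}|v-u|f(v')g(u')\,d\sigma du,\\
Q^-(f,g)(v)&=f(v)A[g](v),\qquad A[g](v)=\int_{\R^3}|v-u|g(u)\,du,
\end{align*}
where
\[
v'=\frac{v+u}{2}+\frac{|v-u|}{2}\sigma,\qquad u'=\frac{v+u}{2}-\frac{|v-u|}{2}\sigma .
\]
The solutions of \eqref{eq:B} are the solutions of the Boltzmann equation on $\T^3$ that do not depend on $x_2$ and $x_3$.

Every datum with finite mass, energy and entropy has a global renormalized solution, by the theory of DiPerna and Lions \cite{DL89,DL91}. Uniqueness is known only under further assumptions. Most of them imply that the macroscopic density is bounded in $x$. This is the case for solutions with a Maxwellian upper bound \cite{KS78}, for the perturbative solutions of \cite{DHWY17,GMM17,Uka74}, and for the solutions with singular velocity distributions recently constructed by Qi \cite{Qi26}. See also the weak-strong uniqueness theorem of Lions \cite{Lio94}.

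In one space dimension the mass is scale invariant and the entropy prevents it from concentrating, so that much more is known. Arkeryd \cite{Ark88} and Cercignani \cite{Cer92,Cer05} treated large data without renormalization for certain collision kernels. Biryuk-Craig-Panferov \cite{BCP06} and Wynter \cite{Wyn23} obtained unique global solutions with bounded density for truncated kernels. Very recently, Zhu \cite{Zhu26} proved that \eqref{eq:B} itself is globally well-posed for all bounded data with sufficient polynomial decay in $v$.

There are far fewer results in the negative direction. Wennberg \cite{Wen99} found nonunique homogeneous solutions with increasing energy. Nonuniqueness of renormalized solutions on $\T^3$ was obtained in two recent preprints of OpenAI \cite{OAI1,OAI2}, the second of which includes the local conservation laws. That construction uses cold jets which at the spatial scale $s$ have density of order $1/s$ and mass of order $s^2$. This concentration is three-dimensional, and it is critical for the scaling $f\mapsto\lambda f(\lambda t,\lambda x,v)$. To our knowledge, two questions have remained open. Are finite-entropy solutions unique in one space dimension? In any dimension, does a scaling-subcritical bound on the density in $L_t^\infty L_x^p$, with $p$ large but finite, imply uniqueness?

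Our starting point is the work of Chen-Shen-Zhang \cite{CSZ26}, which continues \cite{CDP19,CH24,CGSZ26}. They show that near a Maxwellian on $\R^3$ the solution map is Lipschitz in $L_v^2H_x^s$ for $s>1$ and is not uniformly continuous for $s<1$, although the scaling exponent is $\frac12$. Their idea is to exploit the different behavior of the two collision terms under free transport. The gain term disperses, and in their bilinear estimates the factor $|v-u|$ of the kernel cancels a Jacobian. The loss term can act at order one on a configuration of thin tubes whose gain term is only an error. We use this asymmetry to answer both questions in the negative.

To state the results, let $\mu(v)=e^{-2|v|^2}$. We define the weighted density, the relative entropy and the entropy dissipation by
\begin{gather*}
R[f]=\int_{\R^3}e^{|v|^2}|f|\,dv,\qquad
\cH(f)=\iint\Big(f\log\frac f\mu-f+\mu\Big)dxdv,\\
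\mathcal{D}(f)=\frac14\int|v-u|\big(f(v')f(u')-f(v)f(u)\big)\log\frac{f(v')f(u')}{f(v)f(u)}\,d\sigma dudvdx .
\end{gather*}

\begin{definition}
A \emph{conservative solution} on $[0,T]$ is a nonnegative distributional solution $f\in C([0,T];L^1(\T\times\R^3))$ of \eqref{eq:B} such that $R[f]\in L^\infty(0,T;L^2(\T))$ and
\[
\cH(f(t))+\int_0^t\mathcal{D}(f(s))\,ds\leq\cH(f^{\ini})<\infty,\qquad 0\leq t\leq T.
\]
\end{definition}
For such a solution, $Q^+(f,f)$ and $Q^-(f,f)$ belong to $L_t^\infty L^1_{x,v}$ with every polynomial weight. Hence $f$ is a mild and a renormalized solution, and it satisfies the local conservation laws of mass, momentum and energy.

\begin{theorem}[Nonuniqueness]\label{thm:main}
Let $0\leq F(x,v)\leq C_F\mu(v)$. There is $T>0$, depending only on $C_F$, with the following property. For every $p_0\in[1,\infty)$ and $\ve\in(0,1)$ there is $b^{\ini}\geq0$, supported in $[0,\ve]\times\{|v|\leq4\}$ and satisfying
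\[
\n{R[b^{\ini}]}_{L^{p_0}(\T)}+\iint b^{\ini}\log(1+b^{\ini})\,dxdv\leq\ve,
\]
such that the datum $f^{\ini}=F+b^{\ini}$ has a family $(f^\theta)_{\theta\in[0,1]}$ of conservative solutions on $[0,T]$ with
\begin{equation}\label{eq:allp}
\sup_{t}\n{R[f^\theta(t)]}_{L^p(\T)}<\infty\qquad\text{for every }p<\infty .
\end{equation}
If $\theta\neq\theta'$, then for every $t>0$ the mass densities of $f^\theta$ and $f^{\theta'}$ differ on a subset of $(0,t)\times\T$ of positive measure.
\end{theorem}

In particular, the data with a continuum of solutions are dense among nonnegative functions for each norm $\n{R[\cdot]}_{L^p}$ with $p<\infty$. Each $f^\theta$ is a weak limit of bounded solutions of \eqref{eq:B} whose data converge to $f^{\ini}$ in all these norms. Near equilibrium the solutions are global.

\begin{theorem}[Global Nonuniqueness]\label{thm:global}
There is $L_0<\infty$ such that, if $F=\mu1_{\{|v|\leq L\}}$ with $L_0\leq L\leq\infty$, then Theorem \ref{thm:main} holds with $[0,\infty)$ in place of $[0,T]$.
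\end{theorem}

The integrability in \eqref{eq:allp} cannot be improved to boundedness, or even to exponential integrability. This follows from the classical weighted $L^1$ estimate of Di Blasio \cite{DiB74} and the argument of Yudovich \cite{Yud63}. We include the proof for completeness.

\begin{proposition}[Endpoint Uniqueness]\label{prop:unique}
A datum has at most one conservative solution such that $\sup_{t}\sup_{p\geq1}p^{-1}\n{R[f(t)]}_{L^p(\T)}<\infty$.
\end{proposition}

Thus the condition $R[f]\in L^\infty_tL^p_x$ implies uniqueness if and only if $p=\infty$, whereas scaling suggests the threshold $p=1$ in one dimension and $p=3$ in three dimensions. For finite $L$, Theorem \ref{thm:global} contains the nonuniqueness statements of \cite{OAI1,OAI2}, including the bounded velocity support of the datum. From those papers we take the use of cold components at geometrically decreasing scales, together with a vanishing seed. The amplification mechanism is different, and we use no result of \cite{CSZ26,OAI1,OAI2,Zhu26}. Our data are strongly concentrated in velocity, and we make no claim about uniqueness in $L^q_{x,v}$ for $q>1$.

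\subsection{Outline of the Proof}
Consider two thin slabs of almost monokinetic gas. Suppose that their normal velocities differ by a small number $\delta$ and that their tangential velocities differ by an amount of order one. If the difference of their masses is much larger than $\delta$, the lighter slab is absorbed when they cross, and the heavier one loses the same mass. Most of the scattered particles have normal velocities of order one and leave.

We line up a \emph{chain} of $n+1$ slabs, so that what remains of each slab is absorbed by the next. If the mass of the first slab changes by $\xi$, the number of collisions in the $i$-th crossing changes by about $(-1)^i\xi$. We choose the tangential velocities so that only every fourth crossing emits particles with $v_1>2$. These crossings contribute with the same sign, so the number of fast particles changes by an amount of order $n\xi$.

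The $k$-th chain is placed at $x=2t_k$ and runs shortly after the time $t_k=2^{-k}$. Among the particles emitted by chain $k+1$, only the fast ones reach chain $k$ in time. They remove different fractions of its first two slabs, which have mass about $M_k$. This gives
\[
\xi_k\approx\kappa M_kn_{k+1}\xi_{k+1},\qquad\kappa>0 .
\]
We take $n_{k+1}\gg M_k^{-1}$. A seed placed in chain $N$ can then tend to zero as $N\to\infty$ while its effect on each fixed chain persists.

A long chain that runs in a short time must contain dense slabs. To obtain \eqref{eq:allp}, we let the masses decrease from $M_k=2^{-k^2}$ to $2^{-k^3}$ during the first $k^2$ crossings. This does not weaken the perturbation. The largest densities, which are $2^{O(k^2)}$, then occupy a set of measure $2^{-k^3+O(k^2)}$.

In Section \ref{sec:bilinear} we prove the dispersive bilinear estimate and solve the problem with finitely many chains on a uniform time interval. In Section \ref{sec:chains} we construct the chains. The scattered particles change the masses of the slabs by much more than $\xi_k$, and we compensate for this by Brouwer's theorem. Sections \ref{sec:diff} and \ref{sec:lines} estimate the difference of two exact solutions, so that every error is proportional to the perturbation. The amplification is proved in Section \ref{sec:amp}, and Theorem \ref{thm:main} in Section \ref{sec:proof}. Section \ref{sec:global} contains the proofs of Theorem \ref{thm:global} and Proposition \ref{prop:unique}.

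\section{Nonuniqueness}
We write $\Tr=\partial_t+v_1\partial_x$ and $S(t)f(x,v)=f(x-tv_1,v)$. The norm of $L^p(\T)$ is denoted by $\n{\cdot}_p$, and that of $L^1(\T\times\R^3)$ by $\n{\cdot}_{L^1}$. For $\beta\geq0$, let $W_\beta(v)=\lra{v}^\beta e^{|v|^2}$ and
\[
\Pi_\beta[f](x,w)=\int_{\R^2}(W_\beta|f|)(x,w,v_2,v_3)\,dv_2dv_3,\qquad R_\beta[f]=\int_\R\Pi_\beta[f]\,dw .
\]
We put $\Pi=\Pi_0$, and note that $R=R_0$ and $|A[f]|\lesssim\lra{v}R[f]$. Unless stated otherwise, constants depend only on $C_F$. Inequalities between functions, and statements about lines of a given slope, are meant almost everywhere.

\subsection{Dispersive Bilinear Estimates and Bounded Solutions}\label{sec:bilinear}
The gain term is symmetric in its two arguments, and its weak form is
\begin{equation}\label{eq:weak}
\int Q^+(f,g)\varphi\,dv=\iint|v-u|f(v)g(u)\int_{\mathbb{S}^2}\varphi(v')\,d\sigma\,dudv .
\end{equation}
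We shall often use that, for $q\geq0$ on $\T$, $\tau\neq0$ and an interval $I$ of length at most one,
\begin{equation}\label{eq:avg}
\int_Iq(x-\tau w)\,dw\leq\Big(\int_Iq(x-\tau w)^p\,dw\Big)^{1/p}\leq(1+|\tau|^{-1})^{1/p}\n{q}_p .
\end{equation}

The next lemma takes the place of the bilinear estimates of \cite{CSZ26}. The factor $|v-u|$ again cancels a Jacobian. The underlying angular averaging was used in one dimension in \cite{BCP06}.

\begin{lemma}[Dispersive bilinear estimates]\label{lem:bilinear}
We have
\begin{equation}\label{eq:marg}
\Pi_\beta[Q^+(f,g)]\leq\min\big\{R_\beta[f]R_\beta[g],\ \lra{w}^{-2}R_{\beta+2}[f]R_{\beta+2}[g]\big\}.
\end{equation}
Suppose that $|v-u|\leq D\leq\infty$ whenever $f(x,v)g(x,u)\neq0$. Then for $\tau>0$ and $1\leq p\leq\infty$,
\begin{equation}\label{eq:disp}
\n{R_\beta[S(\tau)Q^+(f,g)]}_p\lesssim\min\{1,D\}^{\frac1p}(1+\tau^{-1})^{1-\frac1p}\n{R_\beta[f]R_\beta[g]}_1 .
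\end{equation}
\end{lemma}
\begin{proof}
Conservation of energy gives $W_\beta(v')\leq W_\beta(v)W_\beta(u)e^{-|u'|^2}$. Under $d\sigma$, the component $v_1'$ is uniformly distributed on an interval of length $|v-u|$, and $u_1'=u_1+v_1-v_1'$. Hence \eqref{eq:weak} yields
\begin{gather*}
\Pi_\beta[Q^+(f,g)](x,w)\leq\iint(W_\beta|f|)(x,v)\,(W_\beta|g|)(x,u)\,K_{u,v}(w)\,dudv,\\
K_{u,v}(w)=1_{\{|2w-u_1-v_1|\leq|v-u|\}}\,e^{-(u_1+v_1-w)^2}.
\end{gather*}
Since $K_{u,v}\leq1$ and $\Pi_\beta\leq\lra{w}^{-2}\Pi_{\beta+2}$, we get \eqref{eq:marg}. Since $\int K_{u,v}\,dw\lesssim\min\{1,|v-u|\}$, we get \eqref{eq:disp} for $p=1$. For $p=\infty$ we use
\[
R_\beta[S(\tau)G](x)=\int_0^1\frac1\tau\sum_{j\in\mathbb{Z}}\Pi_\beta[G]\Big(y,\frac{x-y+j}{\tau}\Big)dy
\]
and the bound $\tau^{-1}\sum_jK_{u,v}((z+j)/\tau)\lesssim1+\tau^{-1}$. H\"older's inequality gives the remaining exponents.
\end{proof}

Let $\n{f}_{(\beta)}=\sup_{x,v}W_\beta|f|$. A \emph{bounded solution} is a nonnegative mild solution for which $\n{f(t)}_{(10)}$ is locally bounded in time. Bounded solutions are conservative by the $H$-theorem, see \cite{CIP94}.

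\begin{proposition}[Uniform lifespan]\label{prop:bounded}
There is $T\in(0,1]$, depending only on $C_F$, with the following property. Let $b^{\ini}\geq0$ be bounded and supported in $\{|v|\leq4\}$. Set $\mathfrak{b}_p=\sup_{t\geq0}\n{R_5[S(t)b^{\ini}]}_p$ and assume that $\mathfrak{b}_4\leq1$. Then the datum $F+b^{\ini}$ has a unique bounded solution $f$ on $[0,T]$, and
\begin{equation}\label{eq:Lp}
\n{R_5[f(t)]}_p\leq C_p+\mathfrak{b}_p,\qquad 1\leq p<\infty .
\end{equation}
The solution $g$ of $\Tr g+A[f]g=Q^+(f,f)$, $g(0)=F$, satisfies
\begin{equation}\label{eq:gbd}
R_3[g]\lesssim1 .
\end{equation}
Moreover, $f$ depends continuously on $b^{\ini}\in L^\infty$ in the norm $\sup_t\n{\cdot}_{(9)}$.
\end{proposition}
\begin{proof}
\textbf{Local existence.} Carleman's representation reads
\[
Q^+(f,g)(v)=\frac1\pi\int\frac{f(v')}{|v-v'|}\int_{v+(v'-v)^\perp}g(u')\,du'\,dv',
\]
where $du'$ is the surface measure on the plane. With $u=v'+u'-v$, we have
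\[
W_\beta(v)\lesssim(\lra{v'}^\beta+\lra{u'}^\beta)W_0(v')W_0(u')e^{-|u|^2},
\]
and the integral of $e^{-|u|^2}$ over any plane is at most $\pi$. By the symmetry of $Q^+$, for $\beta=9,10$,
\begin{equation}\label{eq:carl}
\n{Q^+(f,g)}_{(\beta)}\lesssim\n{f}_{(\beta)}\Phi[g]+\n{g}_{(\beta)}\Phi[f],\qquad
\Phi[f]:=\sup_{x,v}\int\frac{(W_0|f|)(x,u)}{|u-v|}\,du .
\end{equation}
Also $\Phi[f]\lesssim\n{f}_{(9)}$ and $\n{fA[h]}_{(9)}\lesssim\n{f}_{(10)}\n{h}_{(9)}$. Hence the iteration
\[
\Tr f_{j+1}+A[f_j]f_{j+1}=Q^+(f_j,f_j)
\]
preserves nonnegativity, is bounded in $\n{\cdot}_{(10)}$ and contracts in $\n{\cdot}_{(9)}$ for a time $c/\n{f^{\ini}}_{(10)}$. The same estimates and Gronwall's lemma give uniqueness and continuous dependence as long as $\n{f}_{(10)}$ stays bounded.

\textbf{Uniform bounds.} We discard the loss term and use \eqref{eq:disp}. For $t\leq1$,
\[
\n{R_5[f(t)]}_p\leq C+\mathfrak{b}_p+C\int_0^t(t-s)^{\frac1p-1}\n{R_5[f(s)]}_2^2\,ds .
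\]
For $p=2$, a continuity argument bounds $\n{R_5[f]}_2$ for as long as $f$ exists, up to a time $T$ depending only on $C_F$. Then \eqref{eq:Lp} follows for all $p$. By \eqref{eq:marg} and \eqref{eq:avg},
\[
R_3[g](t,x)\lesssim1+\int_0^t\!\!\int\lra{w}^{-2}R_5[f]^2(t-\tau,x-\tau w)\,dwd\tau\lesssim1+\sup_s\n{R_5[f(s)]}_4^2\lesssim1 .
\]

\textbf{Continuation.} In this step constants may depend on $\sup b^{\ini}$. Since $f\leq g+S(t)b^{\ini}$, the density $R[f]$ is bounded. By \eqref{eq:marg} and Duhamel's formula, so is $\Pi[f]$. We split the integral defining $\Phi$ at $|u_1-v_1|=\lambda$ and at $|u_1-v_1|=1$, and obtain
\[
\Phi[f]\lesssim\lambda\n{f}_{(10)}+\log(1/\lambda)+1,\qquad0<\lambda<1 .
\]
Thus $\Phi[f]\lesssim\log(2+\n{f}_{(10)})$. By \eqref{eq:carl} and Osgood's lemma, $\n{f}_{(10)}$ stays bounded. Therefore $f$ exists on $[0,T]$.
\end{proof}

\subsection{Chains of Slabs and Absorption}\label{sec:chains}
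Let $k_0$ be a large integer with $2^{1-k_0}\leq T$. We shall enlarge it finitely many times, and no implicit constant will depend on it. We construct one chain for each $k\geq k_0$, and we omit the index $k$ when it is fixed.

\medskip
\noindent\textbf{Parameter selection.} Set
\[
t_k=2^{-k},\qquad M=2^{-k^2},\qquad n=2^{8k^2},\qquad\eta=e^{-k^4}.
\]
Let $r_{-1}=M$, and for $i\geq0$ let
\begin{gather*}
r_i=\max\{2^{-ki}M,\,2^{-k^3}\},\qquad\delta_i=k^{-5}r_{i+1},\qquad d_i=\frac{16^{-k}}{(i+1)^2},\qquad\ell_i=\frac{\delta_id_i}{8},\\
s_i=t_k+4^{-k}\frac{i}{i+1},\qquad s_i'=s_i+d_i,\qquad I_i=[s_i,s_i'].
\end{gather*}
Slab $i$ will have mass $r_i$ at time $s_i$, and slab $i+1$ will cross it during $I_i$ with relative normal speed $\delta_i$. Since $s_{i+1}-s_i\geq\frac124^kd_i$, the intervals $I_i$ are disjoint and lie in $[t_k,t_k+4^{-k}]$.

For $0\leq i\leq n$, define the centers and the regions of the slabs by
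\[
X_0(t)=2t_k,\qquad X_{i+1}(t)=X_i(t)+\delta_i\Big(t-s_i-\frac{d_i}2\Big),\qquad U_i(t)=\{|x-X_i(t)|\leq\ell_i\}.
\]
Let $w_i$ be the slope of $X_i$, and let
\[
c_i=3,\ 0,\ -1,\ -3\qquad\text{for }i\equiv0,\ 1,\ 2,\ 3\pmod 4 .
\]
Thus $|c_i-c_{i+1}|=6$ if $i\equiv3\pmod4$, and $1\leq|c_i-c_{i+1}|\leq3$ otherwise. Let $\phi_i$ be the uniform probability density on
\[
\{(x,v):\ |x-X_i(0)|\leq\ell_i/2,\ |v-(w_i,c_i,0)|\leq\eta\}.
\]
A \emph{characteristic of slab $i$} is a trajectory $(x+tv_1,v)$ starting in this set. Finally, put
\[
\rho_i=r_{i-1}/\ell_i,\qquad\varrho_i(t,x)=\rho_i1_{U_i(t)}(x).
\]

\begin{lemma}[Geometry and summation bounds]\label{lem:geom}
For $t\in[0,1]$ the following hold.
\begin{enumerate}
\item $U_i(t)\subset\{|x-2t_k|\leq2M\}$. The characteristics of slab $i$ stay in $U_i(t)$ and have $|v_1|\leq2M$. Moreover, $r_{i-1}R_5[S(t)\phi_i]\lesssim\varrho_i$.
\item $U_{i+1}(t)$ lies strictly to the left of $U_i(t)$ for $t\leq s_i$, and strictly to its right for $t\geq s_i'$.
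\item If $j\geq i+2$ and $t\leq s_i'$, then $U_i(t)\cap U_j(t)=\emptyset$.
\end{enumerate}
In addition, with sums over $0\leq i\leq n$,
\begin{gather}
1\leq\rho_i\leq2^{7k}(i+1)^2,\qquad
(\rho_i+\rho_{i+1})d_i\leq\begin{cases}2^{3k}&\text{for all }i,\\40k^5&\text{for }i\geq k^2,\end{cases}\label{eq:rho}\\
\sum_i(i+1)r_{i-1}\lesssim M,\qquad\sum_{i\geq2}r_{i-1}\lesssim2^{-k}M,\qquad\sum_i(i+1)\n{\varrho_i}_p\leq C_p2^{7k}M^{\frac1p}.\label{eq:sums}
\end{gather}
\end{lemma}
\begin{proof}
Assertion (1) follows from $\sum_i\delta_i\leq M$ and $\eta\leq\ell_i/2$. For (2), note that $\ell_{i+1}\leq\ell_i$, and that $X_{i+1}-X_i$ is increasing and equals $-4\ell_i$ at $s_i$ and $4\ell_i$ at $s_i'$. In the situation of (3), we use $\delta_{i+1}\geq2^{-k}\delta_i$ to get
\[
X_j(t)-X_i(t)\leq\tfrac12\delta_id_i-\delta_{i+1}(s_{i+1}-s_i')\leq\delta_id_i\big(\tfrac12-2^{k-1}+2^{-k}\big)\leq-4\ell_i .
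\]
Next, $\rho_id_i=8k^5r_{i-1}/r_{i+1}$ and $d_i\leq4d_{i+1}$. The ratio $r_{i-1}/r_{i+1}$ is at most $4^k$, and it equals one for $i\geq k^2$. This gives \eqref{eq:rho}. Finally, $\n{\varrho_i}_p\leq\rho_ir_{i-1}^{1/p}$. Each sum in \eqref{eq:sums} is therefore bounded by a geometrically convergent series plus a term $2^{O(k^2)-k^3/p}$, where $p=1$ for the first two sums.
\end{proof}

By (1), different chains occupy disjoint intervals for $t\leq1$. Fix $N\geq k_0$ and consider
\begin{equation}\label{eq:data}
b^{\ini}=\sum_{k=k_0}^N\sum_{i=0}^{n_k}m_{k,i}\phi_{k,i},\qquad0\leq m_{k,i}\leq5r_{k,i-1}.
\end{equation}
The slabs are disjoint at $t=0$, and $\log\sup\phi_{k,i}\lesssim k^4$. Minkowski's inequality and \eqref{eq:sums} give
\begin{equation}\label{eq:small}
\mathfrak{b}_p\leq C_p\sum_{k\geq k_0}2^{7k-k^2/p},\qquad\iint b^{\ini}\log(1+b^{\ini})\lesssim\sum_{k\geq k_0}k^42^{-k^2}.
\end{equation}
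Hence Proposition \ref{prop:bounded} applies, with bounds independent of $N$ and of the masses. The solution decomposes as $f=g+\sum_{k,i}b_{k,i}$, where
\begin{equation}\label{eq:b}
b_{k,i}(t,x+tv_1,v)=m_{k,i}\phi_{k,i}(x,v)\exp\Big(-\int_0^tA[f](s,x+sv_1,v)\,ds\Big).
\end{equation}
In particular, $R_5[b_{k,i}]\lesssim\varrho_{k,i}$.

\begin{lemma}[Marginal of the scattered part]\label{lem:Theta}
We have $\Pi_1[g](t,x,w)\leq\Theta(w)$, where $\n{\Theta}_{L^4(\R)}\lesssim1$ and $\Theta(w)\lesssim w^{-2}$ for $|w|\geq1$.
\end{lemma}
\begin{proof}
During $[0,1]$, a line of slope $w$ spends in $U_{k,i}$ a time at most
\[
\lambda_{k,i}(w)=\min\big\{1,\ 2\ell_{k,i}(1+|w-w_{k,i}|^{-1})\big\}.
\]
By \eqref{eq:gbd}, $R_3[f]\lesssim1+\sum\varrho_{k,i}$. Duhamel's formula, \eqref{eq:marg} and the triangle inequality in $L^2_t$ show that we may take
\[
\Theta(w)=C\lra{w}^{-2}\Big(1+\sum_{k,i}\rho_{k,i}\lambda_{k,i}(w)^{1/2}\Big)^2 .
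\]
We have $\n{\lambda_{k,i}^{1/2}}_{L^8(-1,1)}\lesssim\ell_{k,i}^{1/8}$, and $\lambda_{k,i}\lesssim\ell_{k,i}$ for $|w|\geq1$. It remains to note that $\sum\rho_{k,i}\ell_{k,i}^{1/8}\lesssim1$, by \eqref{eq:sums} with $p=8$.
\end{proof}

We denote the remaining mass of slab $i$ and the number of its collisions with slab $i+1$ by
\[
a_i=\n{b_i(s_i)}_{L^1},\qquad\cC_i=\int_{I_i}\iint b_iA[b_{i+1}]=\int_{I_i}\iint b_{i+1}A[b_i],
\]
with $\cC_{-1}=\cC_n=0$. Note that $\cC_i\leq a_i\leq m_i$.

\begin{lemma}[Absorption]\label{lem:abs}
If $i<n$ and $a_{i+1}\geq r_{i+1}/2$, then $\int_{I_i}A[f]\,dt\geq k^4$ along every characteristic of slab $i$. In particular, $R[b_i]\lesssim\eta\varrho_i$ for $t\geq s_i'$.
\end{lemma}
\begin{proof}
Let $(x+tv_1,v)$ be such a characteristic and let $u$ be a velocity of slab $i+1$. Then $|u-v|\geq\frac12$ and $0<u_1-v_1\leq2\delta_i$. Since $b_{i+1}$ decreases along its characteristics, for $t\in I_i$ we have
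\[
b_{i+1}(t,x+tv_1,u)\geq b_{i+1}(s_{i+1},y(t),u),\qquad y(t)=x+tv_1+(s_{i+1}-t)u_1 .
\]
By Lemma \ref{lem:geom}(2), every characteristic of slab $i+1$ meets the given one during $I_i$. Hence $y(I_i)$ covers the support of $b_{i+1}(s_{i+1},\cdot,u)$. Changing variables from $t$ to $y$, we get
\[
\int_{I_i}A[b_{i+1}](t,x+tv_1,v)\,dt\geq\frac{a_{i+1}}{4\delta_i}\geq\frac{k^5}{8}\geq k^4.\qedhere
\]
\end{proof}

\begin{proposition}[Choice of the masses]\label{prop:tune}
For each $N$ there are masses $m_{k,i}\in[0,4r_{k,i-1}]$ such that $a_{k,i}=r_{k,i}$ for all $k_0\leq k\leq N$ and $0\leq i\leq n_k$. They satisfy
\begin{equation}\label{eq:m01}
m_{k,0}=M_k(1+O(2^{-k})),\qquad m_{k,1}=M_k(1+O(2^{-k})).
\end{equation}
\end{proposition}
\begin{proof}
By Proposition \ref{prop:bounded} and \eqref{eq:b}, the map
\[
m\longmapsto\big(\min\{4r_{k,i-1},\ m_{k,i}+r_{k,i}-a_{k,i}(m)\}\big)_{k,i}
\]
is continuous from the box $\prod[0,4r_{k,i-1}]$ to itself. Take a fixed point. For each $(k,i)$, either $a_i=r_i$, or $a_i<r_i$ and $m_i=4r_{i-1}$.

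Fix $k$ and suppose that $a_j=r_j$ for all $j<i$. During $[0,s_i]$, slab $i$ meets no slab $j>i$. It meets a slab $j\leq i-2$ only after $s_j'$, when Lemma \ref{lem:abs} applies. Its own velocities differ by at most $2\eta$. By \eqref{eq:gbd}, we therefore have $A[f-b_{i-1}]\lesssim1+\eta\sum_j\rho_j\lesssim1$ on its support. Consequently
\begin{equation}\label{eq:bal}
a_i=m_i(1-O(t_k))-\cC_{i-1}.
\end{equation}
Since $\cC_{i-1}\leq r_{i-1}$, the case $m_i=4r_{i-1}$ would give $a_i\geq2r_{i-1}>r_i$. Thus $a_i=r_i$ for all $i$, by induction.

Formula \eqref{eq:bal} now gives the claim for $m_0$. During $I_0$, slab $0$ loses the mass $M(1-O(\eta))$, and only $O(d_0M)$ of this loss is not due to slab $1$. Hence $\cC_0=M(1+O(2^{-k}))$. As $r_1=2^{-k}M$, formula \eqref{eq:bal} gives the claim for $m_1$.
\end{proof}

\subsection{Estimates for the Difference of Two Solutions}\label{sec:diff}
With $\mathbf{e}=(0,1,0)$, define
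\[
\psi_c(u)=1_{\{u_1>2\}}\frac{|u-c\mathbf{e}|}{u_1},\qquad\Lambda(c)=2\int_{\mathbb{S}^2}\psi_c(3\sigma)\,d\sigma,\qquad\kappa=\frac{\Lambda(3)-\Lambda(0)}4 .
\]
The function $\Lambda$ is even, and $|3\sigma-3\mathbf{e}|+|3\sigma+3\mathbf{e}|>2|3\sigma|$ when $\sigma_1\neq0$. Hence $\kappa>0$. Let
\begin{equation}\label{eq:zeta}
\zeta_{k_0}=2^{-2k_0^3},\qquad\zeta_k=\kappa M_kn_{k+1}\zeta_{k+1}.
\end{equation}
Since $\kappa M_kn_{k+1}\geq2^{7(k+1)^2}$, this sequence decreases and satisfies $\zeta_k\leq2^{-2k^3}$.

For $\theta\in[0,1]$, let $f^{N,\theta}$ be the bounded solution with the masses of Proposition \ref{prop:tune}, except that $m_{N,0}$ is increased by $\theta\zeta_N$. We call $\theta$ \emph{good} if this solution satisfies $a_{k,i}\geq r_{k,i}/2$ for all $(k,i)$. Until the end of Section \ref{sec:amp}, we fix $N$ and a good $\theta$. Lemma \ref{lem:abs} then applies to both $f^{N,\theta}$ and $f^{N,0}$. No constant will depend on $N$ or $\theta$.

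A bar denotes the average of a quantity over these two solutions. We write
\[
h=f^{N,\theta}-f^{N,0}=\gamma+\sum_{k,i}\alpha_{k,i},
\]
where $\gamma$ and $\alpha_{k,i}$ are the differences of the parts $g$ and $b_{k,i}$. Then
\begin{align}
\Tr\alpha_{k,i}+A[\bar f]\alpha_{k,i}&=-\bar b_{k,i}A[h],\label{eq:alpha}\\
\Tr\gamma+A[\bar f]\gamma&=2Q^+(\bar f,h)-\bar gA[h],\qquad\gamma(0)=0.\label{eq:gamma}
\end{align}
We measure the difference by
\begin{gather*}
z_k(t)=\sum_i\n{\alpha_{k,i}(t)}_{L^1},\qquad Y(t)=\int_0^t\n{R[\gamma(s)]}_2\,ds,\\
B(t)=\sup_{s\leq t}\Big(\n{R[\gamma(s)]}_1+\sum_kz_k(s)\Big).
\end{gather*}
The first estimate below says that collisions within a chain do not increase $z_k$, however dense the slabs are.

\begin{lemma}[Loss term estimates]\label{lem:loss}
For $0\leq t'\leq t\leq T$,
\begin{equation}\label{eq:contr}
z_k(t)\leq z_k(t')+C\sum_i\int_{t'}^t\n{R[\bar b_{k,i}]R[\gamma]}_1\,ds .
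\end{equation}
For $i<n$ and $t\geq s_i'$,
\begin{equation}\label{eq:dead}
R[\bar b_i]\lesssim\eta\varrho_i,\qquad\n{\alpha_i(t)}_{L^1}\lesssim\eta\rho_iB(t).
\end{equation}
At every time $t\leq T$,
\begin{equation}\label{eq:stray}
\eta^{\frac12}\sum_i\n{R[\bar b_i]R[\alpha_i]}_1+\sum_{|i-j|\geq2}\n{R[\bar b_j]R[\alpha_i]}_1\leq\eta^{\frac13}B(t).
\end{equation}
\end{lemma}
\begin{proof}
On the support of chain $k$ we have $h=\gamma+\sum_j\alpha_j$. By \eqref{eq:alpha},
\[
\frac{dz_k}{dt}\leq-\sum_{i,j}\iint|\alpha_i|A[\bar b_j]+\sum_{i,j}\iint\bar b_iA[|\alpha_j|]+\sum_i\iint\bar b_iA[|\gamma|].
\]
The first two sums cancel, which proves \eqref{eq:contr}.

Let $\Delta m_i$ be the difference of the initial masses of slab $i$. By \eqref{eq:b} and Lemma \ref{lem:abs}, for $t\geq s_i'$ we have
\[
|\alpha_i|\leq\eta\phi_i\Big(\Delta m_i+m_i\int_0^t|A[h]|\,ds\Big)
\]
along the characteristics of slab $i$. After integration, the right side is at most $\eta(\Delta m_i+C\int_0^t\n{\varrho_iR[h]}_1ds)$. This gives \eqref{eq:dead}.

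If $|i-j|\geq2$, the slabs $i$ and $j$ overlap only when \eqref{eq:dead} applies to the one with the smaller index. The left side of \eqref{eq:stray} is therefore at most $C\eta^{1/2}n^2(\max_i\rho_i)^2B\leq2^{O(k^2)}\eta^{1/2}B$.
\end{proof}

Let $\cI[G]$ be the solution of $\Tr u+A[\bar f]u=G$ with $u(0)=0$, so that
\[
|\cI[G](t)|\leq\int_0^tS(t-s)|G(s)|\,ds.
\]
We write the right side of \eqref{eq:gamma} as $\sum_k(G_k+G_k')+G''$, where
\begin{align*}
G_k&=2\sum_{|i-j|=1}Q^+(\bar b_{k,j},\alpha_{k,i}),\\
G_k'&=2\sum_{|i-j|\neq1}Q^+(\bar b_{k,j},\alpha_{k,i})+\sum_i\big(2Q^+(\bar g,\alpha_{k,i})-\bar gA[\alpha_{k,i}]\big),\\
G''&=2Q^+(\bar f,\gamma)-\bar gA[\gamma].
\end{align*}
Both $G_k$ and $G_k'$ are supported in $\{|x-2t_k|\leq2M_k\}$. The main sources $G_k$ are measured by
\[
q_k=\sum_{|i-j|=1}R[\bar b_{k,j}]R[\alpha_{k,i}],\qquad P_k=\int_0^T\n{q_k}_1dt,\qquad E(t)=\theta\zeta_N+\sum_k\int_0^t\n{q_k}_1ds .
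\]
By Lemma \ref{lem:geom}(2),
\begin{equation}\label{eq:q}
\n{q_k(t)}_1\lesssim z_k(t)\sum_{i<n}(\rho_i+\rho_{i+1})1_{I_i}(t).
\end{equation}
Finally, for a function $G(x,v)$ we introduce the norm
\[
[G]=\n{R[G]}_1+\sup_{0<\tau\leq1}\tau^{1/2}\n{R[S(\tau)G]}_2 .
\]
It is chosen so that
\begin{equation}\label{eq:duh}
\n{R[\cI[G](t)]}_1\leq\int_0^t[G(s)]\,ds,\qquad\int_0^t\n{R[\cI[G](s)]}_2\,ds\leq2t^{1/2}\int_0^t[G(s)]\,ds .
\end{equation}

\begin{lemma}[Source estimates]\label{lem:source}
We have
\begin{equation}\label{eq:sizes}
[G_k]\lesssim\n{q_k}_1,\qquad[G_k']\lesssim z_k+\eta_k^{1/3}B,\qquad[G'']\lesssim\n{R[\gamma]}_2 .
\end{equation}
Consequently, for $t\leq2t_{k_0}$,
\begin{equation}\label{eq:BY}
B(t)\lesssim E(t),\qquad Y(t)\lesssim t^{1/2}E(t).
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{eq:disp}, $[Q^+(f_1,f_2)]\lesssim\min\{1,D\}^{1/2}\n{R[f_1]R[f_2]}_1$. For collisions within one slab we may take $D=2\eta$.

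For any function $u$, Lemma \ref{lem:Theta} gives $\Pi[\bar gA[u]]\lesssim\Theta(w)R[u]$. If $\varphi\in L^2(\T)$ and $\tau\leq1$, then \eqref{eq:avg} gives
\[
\int\Theta(w)|\varphi(y+\tau w)|\,dw\lesssim\tau^{-1/2}\n{\varphi}_2\sum_{j\in\mathbb{Z}}\n{\Theta}_{L^2(j,j+1)}\lesssim\tau^{-1/2}\n{\varphi}_2 .
\]
By duality, $[\bar gA[u]]\lesssim\n{R[u]}_1$. Together with \eqref{eq:Lp}, \eqref{eq:gbd} and \eqref{eq:stray}, these bounds give \eqref{eq:sizes}.

We now apply \eqref{eq:duh}, and sum \eqref{eq:contr} over $k$ using $\n{R[\bar f]}_2\lesssim1$. This yields
\[
Y\lesssim t^{1/2}(E+tB+Y),\qquad B\lesssim E+tB+Y .
\]
All these quantities are finite, so \eqref{eq:BY} follows when $k_0$ is large.
\end{proof}

\subsection{Estimates along Lines}\label{sec:lines}
The bound \eqref{eq:BY} alone would estimate the effect of $\gamma$ on a slab of mass $M$ with a factor of about $M^{1/2}$. We need the factor $M$, and for this we integrate along lines.

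Fix $k$. A \emph{$k$-line} is a line $\Gamma(t)=x_0+t\omega$ with $|\omega|\leq2M$ and $|\Gamma(t)-2t_k|\leq2M$ on $[0,1]$. The characteristics of chain $k$ follow $k$-lines, and each region $U_i$ is a union of parallel $k$-lines. We split $\gamma=\gamma^{\rm sig}+\gamma^{\rm own}+\gamma^{\rm ext}$, where
\[
\gamma^{\rm sig}=\cI[G_{k+1}],\qquad\gamma^{\rm own}=\cI[G_k+G_k'].
\]
All quantities attached to a chain with index larger than $N$ are zero.

\begin{lemma}[External errors]\label{lem:ext}
For every $k$-line $\Gamma$ and $t\leq s'_{n}$,
\[
\int_0^tR[\gamma^{\rm ext}](s,\Gamma(s))\,ds\lesssim\sum_{j\geq k+2}P_j+2^{-k/2}E(t).
\]
\end{lemma}
\begin{proof}
For any source $G$,
\[
\int_0^tR[\cI[G]](s,\Gamma(s))\,ds\leq\int_0^t\!\int_\R\!\int_0^{2t_k}\Pi[G]\big(s,\Gamma(s)-\tau(w-\omega),w\big)\,d\tau dwds .
\]
We apply \eqref{eq:avg} in the variable $\tau$. The region $|w-\omega|\geq\frac18$ then contributes at most $9\int_0^t[G]\,ds$.

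In the region $|w-\omega|<\frac18$, the source is evaluated within distance $t_k/4$ of $\Gamma(s)$. If $j\neq k$, the supports of $G_j$ and $G_j'$ are at distance at least $t_k/2$ from $\Gamma(s)$, so these sources do not contribute. For $G''$, we have
\[
\Pi[G'']\lesssim(1+\Theta(w))q,\qquad q=(1+R[\bar f])R[\gamma],\qquad\n{q}_{3/2}\lesssim\n{R[\gamma]}_2,
\]
by \eqref{eq:marg}, Lemma \ref{lem:Theta} and \eqref{eq:Lp} with $p=6$. By \eqref{eq:avg}, its contribution is at most
\[
CY(t)\int_{|w-\omega|<1/8}(1+\Theta(w))|w-\omega|^{-2/3}\,dw\lesssim Y(t).
\]
Here we used that $\Theta\in L^4$ and $|w|^{-2/3}\in L^{4/3}_{\rm loc}$.

For $j<k$, the source $G_j$ vanishes on $[0,t]$. By \eqref{eq:sizes}, the total is therefore at most $C(\sum_{j\geq k+2}P_j+tB+Y)$. We conclude by \eqref{eq:BY}.
\end{proof}

Let $J_{k,i}$ be the difference of the collision numbers $\cC_{k,i}$ of the two solutions. For $0\leq i<n_k$,
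\[
J_{k,i}=\int_{I_{k,i}}\iint\big(\alpha_{k,i}A[\bar b_{k,i+1}]+\bar b_{k,i}A[\alpha_{k,i+1}]\big).
\]
Let $\cJ_k$ be the sum of the $J_{k,i}$ over the $n_k/4$ indices $0\leq i<n_k$ with $i\equiv3\pmod4$.

\begin{lemma}[The signal from the preceding chain]\label{lem:sig}
For every $k$-line $\Gamma$,
\begin{equation}\label{eq:sigabs}
\int_0^{s_n'}R[\gamma^{\rm sig}](t,\Gamma(t))\,dt\lesssim P_{k+1},\qquad
\int_{t_k}^{s_n'}R[\gamma^{\rm sig}](t,\Gamma(t))\,dt\lesssim2^{-k}P_{k+1}.
\end{equation}
For every characteristic $(\Gamma(t),v)$ of slab $i$ of chain $k$,
\begin{equation}\label{eq:sig}
\int_0^{t_k}A[\gamma^{\rm sig}](t,\Gamma(t),v)\,dt=\Lambda(c_i)\cJ_{k+1}+O(2^{-k/2}P_{k+1}).
\end{equation}
\end{lemma}
\begin{proof}
On the support of $G_{k+1}(s,y,u)$ we have
\[
s=\tfrac12t_k+O(4^{-k}),\qquad y=t_k+O(4^{-k}),\qquad|u|\leq6 .
\]
A particle starting there cannot go around the torus before time $2t_k$. It meets $\Gamma$ by a time $t\in[t_k,s_n']$ exactly when $u_1\geq u_*$, where
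\[
u_*=\frac{\Gamma(t)-y}{t-s}=2+O(2^{-k}).
\]
In Duhamel's formula we change variables from the meeting time to $y$, and find
\begin{equation}\label{eq:flux}
\int_0^t\gamma^{\rm sig}(t',\Gamma(t'),u)\,dt'=\iint\frac{1_{\{u_1\geq u_*\}}}{u_1-\omega}\,e^{-\mathcal{A}(s,y,u)}G_{k+1}(s,y,u)\,dyds .
\end{equation}
Here $\mathcal{A}\geq0$ is the integral of $A[\bar f]$ along the trajectory up to the meeting time. By \eqref{eq:marg}, $\Pi[G_{k+1}]\leq2q_{k+1}$. This proves the first bound in \eqref{eq:sigabs}. It also proves the second, since meetings during $[t_k,s_n']$ correspond to an interval of values of $u_1$ of length $O(2^{-k})$.

To prove \eqref{eq:sig}, we multiply \eqref{eq:flux} with $t=t_k$ by $|u-v|$ and integrate in $u$. By \eqref{eq:avg}, replacing $e^{-\mathcal{A}}$ by $1$ causes an error of at most
\[
C\iint q_{k+1}(s,y)\int_0^{t_k}\!\!\int_{-6}^6R[\bar f](s+\tau,y+\tau w)\,dwd\tau\,dyds\lesssim t_k^{1/2}P_{k+1}.
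\]
Replacing $u_*$, $\omega$ and $v$ by $2$, $0$ and $c_i\mathbf{e}$ causes an error $O(2^{-k}P_{k+1})$. We are left with $\iiint G_{k+1}\psi_{c_i}$, which we compute by \eqref{eq:weak}.

Consider a collision between slabs $j$ and $j+1$ of chain $k+1$. If $j\not\equiv3\pmod4$, the outgoing velocities have first component at most $\frac32+O(M)$, and $\psi_{c_i}$ vanishes on them. If $j\equiv3\pmod4$, they lie on a sphere with center $O(M)$ and radius $3+O(M)$. The mean of $\psi_{c_i}$ over this sphere is $\frac12\Lambda(c_i)+O(M)$. Hence $\iiint G_{k+1}\psi_{c_i}=\Lambda(c_i)\cJ_{k+1}+O(MP_{k+1})$.
\end{proof}

\subsection{Amplification along the Chains}\label{sec:amp}
To distinguish the solutions, we use the average mass in the region of the last slab of chain $k$,
\[
\mathcal{O}_k(f)=\frac1{d_n}\int_{I_n}\int_{U_n(t)}\int_{\R^3}f\,dvdxdt .
\]

\begin{proposition}[Amplification]\label{prop:amp}
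Let $\theta$ be good and let $\xi_k=\theta\zeta_k$. For $k_0\leq k\leq N$,
\begin{gather}
\Big|\frac{4\cJ_k}{n_k}+\xi_k\Big|\leq2^{-k/4}\xi_k,\qquad P_k\leq k^6n_k\xi_k,\label{eq:ind}\\
\sup_{t_k\leq t\leq s_n'}z_k(t)\lesssim\xi_k,\qquad|\mathcal{O}_k(h)-\xi_k|\leq2^{-k/4}\xi_k.\label{eq:out}
\end{gather}
\end{proposition}
\begin{proof}
We argue by downward induction. Fix $k$ and assume \eqref{eq:ind} for all indices in $(k,N]$, which is no assumption if $k=N$. Write
\[
\xi=\xi_k,\qquad Z=\sup_{t\leq s_n'}z_k(t),\qquad\cN=k^62^{-k/2}\xi+2^{-k}Z .
\]
By \eqref{eq:zeta}, $n_{k+1}\xi_{k+1}=\xi/(\kappa M)$ and $n_{j+1}\xi_{j+1}=\kappa^{-1}2^{-7j^2}n_j\xi_j$. Therefore
\begin{equation}\label{eq:past}
M|\cJ_{k+1}|\lesssim\xi,\qquad MP_{k+1}\lesssim k^6\xi,\qquad M\sum_{j\geq k+2}P_j\lesssim2^{-k}\xi .
\end{equation}
Together with \eqref{eq:q} and \eqref{eq:rho}, this gives
\begin{equation}\label{eq:Ei}
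E(s_i')\lesssim E_i:=k^6\xi/M+(i+1)2^{3k}Z .
\end{equation}
In particular, by \eqref{eq:BY},
\begin{equation}\label{eq:negl}
\eta^{1/3}B(s_n')\lesssim\cN .
\end{equation}

\medskip
\textbf{The error terms.} We claim that
\begin{equation}\label{eq:noise}
\sum_i\int_0^{s_i'}\n{\varrho_i(R[\gamma^{\rm own}]+R[\gamma^{\rm ext}])}_1\,dt\lesssim\cN .
\end{equation}
For $\gamma^{\rm ext}$, we integrate Lemma \ref{lem:ext} over the lines that fill $U_i$. By \eqref{eq:past}, \eqref{eq:Ei} and \eqref{eq:sums}, the sum is at most
\[
C2^{-k/2}\sum_ir_{i-1}E_i\lesssim2^{-k/2}(k^6\xi+2^{3k}MZ)\lesssim\cN .
\]
For $\gamma^{\rm own}$, we use the Cauchy-Schwarz inequality with \eqref{eq:duh}, \eqref{eq:sizes}, \eqref{eq:q} and \eqref{eq:negl}. The sum is at most
\[
C\sum_i\n{\varrho_i}_2\big((i+1)2^{3k}Z+\cN\big)\lesssim2^{10k}M^{1/2}Z+\cN\lesssim\cN .
\]
This proves \eqref{eq:noise}.

After the time $s_i'$ we use \eqref{eq:dead} and \eqref{eq:negl}, which give
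\[
\sum_{i<n}\int_{s_i'}^{s_n'}\n{R[\bar b_i]R[\gamma]}_1\,dt\lesssim\eta B(s_n')\sum_i\rho_i\lesssim\cN .
\]
Adding the contribution of $\gamma^{\rm sig}$ from \eqref{eq:sigabs} and \eqref{eq:past}, we obtain
\begin{equation}\label{eq:hits}
\sum_i\int_0^{s_n'}\n{R[\bar b_i]R[\gamma]}_1\,dt\lesssim k^6\xi+\cN,\qquad
\sum_i\int_{t_k}^{s_n'}\n{R[\bar b_i]R[\gamma]}_1\,dt\lesssim\cN .
\end{equation}
Since $z_k(0)\leq\xi$, the first bound and \eqref{eq:contr} give $Z\lesssim k^6\xi+2^{-k}Z$. Hence
\begin{equation}\label{eq:Z}
Z\lesssim k^6\xi,\qquad\cN\lesssim k^62^{-k/2}\xi .
\end{equation}

\medskip
\textbf{The difference at time $t_k$.} During $[0,t_k]$, the slabs of chain $k$ are disjoint. Along a characteristic of slab $i$, the collision frequencies of both solutions are therefore $O(1+\eta\rho_i)=O(1)$. By \eqref{eq:b}, on this characteristic
\[
\alpha_i(t_k)=\phi_i\Big((1+O(t_k))\Delta m_i-(1+O(t_k))m_i\int_0^{t_k}A[\gamma+\alpha_i]\,dt\Big).
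\]
Here $\Delta m_i=\xi$ if $(k,i)=(N,0)$, and $\Delta m_i=0$ otherwise. The terms $A[\alpha_i]$ contribute at most $C\eta Z\max_i\rho_i\lesssim\cN$ to the sum of the $L^1$ norms. By \eqref{eq:noise}, \eqref{eq:sig} and \eqref{eq:past},
\begin{equation}\label{eq:input}
\sum_i\n{\alpha_i(t_k)-\chi_iS(t_k)\phi_i}_{L^1}\lesssim\cN,\qquad\chi_i=\Delta m_i-m_i\Lambda(c_i)\cJ_{k+1}.
\end{equation}
By \eqref{eq:past} and \eqref{eq:sums}, $|\chi_0|+|\chi_1|\lesssim\xi$ and $\sum_{i\geq2}|\chi_i|\lesssim2^{-k}\xi$.

If $k=N$, then $\chi_0-\chi_1=\xi$. If $k<N$, then \eqref{eq:m01} gives $\chi_0-\chi_1=-4\kappa M\cJ_{k+1}+O(2^{-k}\xi)$, and we apply \eqref{eq:ind} for $k+1$ and \eqref{eq:zeta}. Set $y_i(t)=\iint\alpha_i(t)$. In both cases we find a number $\vartheta$ with $|\vartheta|\leq2^{-(k+1)/4}$ such that
\begin{equation}\label{eq:start}
y_0(t_k)-y_1(t_k)=(1+\vartheta)\xi+O(\cN),\qquad\sum_{i\geq2}|y_i(t_k)|\lesssim\cN,\qquad z_k(t_k)\lesssim\xi .
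\end{equation}

Now \eqref{eq:contr}, the second bound in \eqref{eq:hits} and \eqref{eq:Z} give $z_k\lesssim\xi$ on $[t_k,s_n']$. This is the first assertion of \eqref{eq:out}. By \eqref{eq:q} and \eqref{eq:rho},
\[
P_k\leq C\xi(k^22^{3k}+k^5n)\leq k^6n\xi,
\]
since $C$ does not depend on $k$. This is the second assertion of \eqref{eq:ind}.

\medskip
\textbf{Propagation along the chain.} Let $t\in I_n$. We integrate \eqref{eq:alpha} over $[t_k,t]\times\T\times\R^3$ and obtain
\begin{equation}\label{eq:chain}
J_{i-1}+J_i=y_i(t_k)-y_i(t)-e_i(t),\qquad0\leq i\leq n,
\end{equation}
where $J_{-1}=J_n=0$ and
\[
e_i(t)=\int_{t_k}^t\iint\Big(\alpha_iA[\bar g]+\bar b_iA[\gamma]+\sum_{j:|j-i|\neq1}\big(\alpha_iA[\bar b_j]+\bar b_iA[\alpha_j]\big)\Big).
\]
We estimate the three terms by \eqref{eq:gbd}, \eqref{eq:hits} and \eqref{eq:stray}, respectively. For $j=i$ we use that the relative speed is at most $2\eta$. With \eqref{eq:dead} and \eqref{eq:negl}, this gives
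\begin{equation}\label{eq:rest}
\sum_i|e_i(t)|+\sum_{i<n}\n{\alpha_i(t)}_{L^1}\lesssim4^{-k}Z+\cN\lesssim\cN .
\end{equation}
We take alternating sums of \eqref{eq:chain} and use \eqref{eq:start}. Since $n$ is even,
\[
(-1)^iJ_i=(1+\vartheta)\xi+O(\cN)\quad(1\leq i<n),\qquad y_n(t)=(1+\vartheta)\xi+O(\cN).
\]
All indices in the sum $\cJ_k$ are odd, and for large $k$,
\begin{equation}\label{eq:close}
2^{-(k+1)/4}+Ck^62^{-k/2}\leq2^{-k/4}.
\end{equation}
In view of \eqref{eq:Z}, this proves the first assertion of \eqref{eq:ind}.

Finally, $\mathcal{O}_k(\alpha_n)$ is the mean of $y_n$ over $I_n$. The other slabs contribute $O(\cN)$ to $\mathcal{O}_k(h)$, by \eqref{eq:rest}. By \eqref{eq:BY}, \eqref{eq:Ei} and \eqref{eq:Z},
\[
|\mathcal{O}_k(\gamma)|\leq d_n^{-1}(2\ell_n)^{1/2}Y(s_n')\leq2^{O(k^2)-k^3/2}\xi\lesssim\cN .
\]
Using \eqref{eq:close} again, we obtain the second assertion of \eqref{eq:out}.
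\end{proof}

\subsection{Proof of Nonuniqueness}\label{sec:proof}
We use the weak stability theorem of DiPerna and Lions in the periodic box, applied to functions independent of $x_2$ and $x_3$.

\begin{theorem}[\cite{DL89,DL91}]\label{thm:DL}
Let $f^j$ be renormalized solutions on $[0,T]$, $T<\infty$, such that
\[
\sup_j\Big(\sup_{t\leq T}\iint f^j(t)\big(1+|v|^2+|\log f^j(t)|\big)+\int_0^T\mathcal{D}(f^j)\,dt\Big)<\infty .
\]
Then a subsequence converges to a renormalized solution $f\in C([0,T];L^1)$, weakly in $L^1_{t,x,v}$ and weakly in $L^1_{x,v}$ at each time. Moreover, $\int_0^t\mathcal{D}(f)\leq\liminf\int_0^t\mathcal{D}(f^j)$ for every $t$. A renormalized solution with locally integrable gain and loss terms is a distributional solution.
\end{theorem}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Fix $N$. The set of good $\theta$ contains $0$, and it is closed because the finitely many numbers $a_{k,i}$ depend continuously on $\theta$. If $\theta$ is good, then \eqref{eq:out} gives
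\[
a_{k,i}\geq r_{k,i}-C2^{-2k^3}\geq\tfrac34r_{k,i}.
\]
The set is therefore also open in $[0,1]$. Hence every $\theta\in[0,1]$ is good, and
\begin{equation}\label{eq:sep}
|\mathcal{O}_k(f^{N,\theta})-\mathcal{O}_k(f^{N,0})-\theta\zeta_k|\leq2^{-k/4}\zeta_k,\qquad k_0\leq k\leq N .
\end{equation}

The masses of Proposition \ref{prop:tune} depend on $N$. We choose a subsequence along which each of them converges, and call the limits $m_{k,i}$. Let
\[
b^{\ini}=\sum_{k\geq k_0}\sum_{i=0}^{n_k}m_{k,i}\phi_{k,i},\qquad f^{\ini}=F+b^{\ini}.
\]
By \eqref{eq:small} and Lemma \ref{lem:geom}(1), $b^{\ini}$ has the required size and support if $k_0$ is large. For every $\theta$, the data $f^{N,\theta}(0)$ converge to this same function $f^{\ini}$ almost everywhere. They are dominated by $F+\sum5r_{k,i-1}\phi_{k,i}$. By \eqref{eq:small} and dominated convergence,
\[
\n{R[f^{N,\theta}(0)-f^{\ini}]}_p\to0\quad(p<\infty),\qquad\cH(f^{N,\theta}(0))\to\cH(f^{\ini})<\infty .
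\]

The entropy inequality and \eqref{eq:Lp} give the hypotheses of Theorem \ref{thm:DL}. We first extract a subsequence along which $f^{N,0}$ converges to a limit $f^0$. For each $\theta\in(0,1]$, we then extract a further subsequence along which $f^{N,\theta}$ converges to a limit $f^\theta$. By weak lower semicontinuity, each $f^\theta$ satisfies \eqref{eq:allp} and the entropy inequality. It is thus a conservative solution with datum $f^{\ini}$.

The functionals $\mathcal{O}_k$ are weakly continuous on $L^1_{t,x,v}$. Hence \eqref{eq:sep} passes to the limit for every $k\geq k_0$, and
\[
\theta=\lim_{k\to\infty}\frac{\mathcal{O}_k(f^\theta)-\mathcal{O}_k(f^0)}{\zeta_k}.
\]
Since $\mathcal{O}_k$ depends only on the mass density during $[t_k,2t_k]$, the last assertion of the theorem follows.
\end{proof}

\section{Global Solutions and Endpoint Uniqueness}\label{sec:global}
In Section \ref{sec:cont} we combine the dispersive estimate with the damping provided by the Maxwellian, and obtain bounds for all time. We deduce Theorem \ref{thm:global} in Section \ref{sec:pglobal} and prove Proposition \ref{prop:unique} in Section \ref{sec:unique}.

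\subsection{Uniform Estimates near Equilibrium}\label{sec:cont}
The use of small relative entropy to continue solutions goes back to Guo \cite{Guo10} and Duan-Huang-Wang-Yang \cite{DHWY17}, and it also appears in \cite{OAI2}.

\begin{proposition}\label{prop:cont}
There are $L_0<\infty$ and $\ve_0>0$ with the following property. In Proposition \ref{prop:bounded}, let $F=\mu1_{\{|v|\leq L\}}$ with $L\geq L_0$, and assume that $\cH(F+b^{\ini})\leq\ve_0$. Then the bounded solution is global, and \eqref{eq:Lp} holds for all $t\geq0$.
\end{proposition}
\begin{proof}
The function $t\mapsto\n{R_5[f(t)]}_3$ is continuous as long as $f$ exists. Let $K\geq1$ be an absolute constant to be fixed below, and suppose that $\n{R_5[f]}_3\leq2K$ on $[0,t_*]$. The $H$-theorem and the Csisz\'ar-Kullback inequality give $\n{f-\mu}_{L^1}\lesssim\ve_0^{1/2}$. We split the velocities at $|v|=\lambda$ and interpolate between $L^1(\T)$ and $L^3(\T)$, to get
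\[
\n{R_{19/4}[f-\mu]}_2\lesssim\lambda^{-1/4}K+C_\lambda\ve_0^{1/8}K^{3/4}.
\]
Given $K$ and $\ve_1\in(0,1)$, we can therefore choose $\lambda$ and then $\ve_0$ so that
\begin{equation}\label{eq:near}
\n{R_{19/4}[f-\mu]}_2\leq\ve_1\qquad\text{on }[0,t_*].
\end{equation}

\textbf{Lower bound for the collision frequency.} Let $\nu=A[\mu]$, so that $\nu\geq\nu_0\lra{v}$ for some $\nu_0>0$. We have
\[
(\Tr+\nu)(\mu-g)=Q^+(\mu,\mu)-Q^+(f,f)+gA[f-\mu].
\]
Since $f\geq\min\{f,\mu\}$, it follows that
\[
(\Tr+\nu)(\mu-g)_+\leq2Q^+(\mu,|f-\mu|)+\mu A[|f-\mu|].
\]
By \eqref{eq:marg}, the marginal $\Pi$ of the right side is at most $C\lra{w}^{-2}R_2[f-\mu]$. Hence \eqref{eq:avg} and \eqref{eq:near} give
\[
R[(\mu-g)_+]\lesssim R[\mu1_{\{|v|>L_0\}}]+\ve_1\int_0^\infty e^{-\nu_0\tau}(1+\tau^{-1})^{1/2}\,d\tau .
\]
We fix $L_0$ large and $\ve_1$ small, independently of $K$, so that
\[
A[f]\geq A[g]\geq\nu-A[(\mu-g)_+]\geq\nu/2 .
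\]

\textbf{Upper bound for the density.} We have $e^{-\nu\tau/2}\lesssim e^{-\nu_0\tau/4}\tau^{-1/4}\lra{v}^{-1/4}$. Duhamel's formula and \eqref{eq:disp} therefore yield, for $t\leq t_*$,
\[
\n{R_5[f(t)]}_3\leq C+C\sup_{s\leq t_*}\n{R_{19/4}[f(s)]}_2^2\int_0^\infty e^{-\nu_0\tau/4}\tau^{-\frac14}(1+\tau^{-1})^{\frac23}\,d\tau .
\]
The integral converges. By \eqref{eq:near}, the right side is at most an absolute constant, which we take as $K$. The continuity argument closes, so that $\n{R_5[f]}_3\leq K$ and $A[f]\geq\nu_0/2$ throughout the lifespan.

We now repeat the proofs of \eqref{eq:Lp} and \eqref{eq:gbd}, keeping the factor $e^{-\nu_0(t-s)/2}$ in Duhamel's formula. Both bounds then hold uniformly in time. The continuation step of Proposition \ref{prop:bounded} applies on every finite interval, so $f$ is global.
\end{proof}

\subsection{Proof of Global Nonuniqueness}\label{sec:pglobal}
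\begin{proof}[\textbf{Proof of Theorem \ref{thm:global}}]
For the data \eqref{eq:data}, convexity gives
\[
\cH(F+b^{\ini})\leq\int_{|v|>L}\mu\,dv+C\iint b^{\ini}\big(1+\log(1+b^{\ini})\big).
\]
By \eqref{eq:small}, this is at most $\ve_0$ once $L_0$ and $k_0$ are large. By Proposition \ref{prop:cont}, the solutions $f^{N,\theta}$ are global and satisfy \eqref{eq:Lp} uniformly in $t$, $N$ and $\theta$. In Section \ref{sec:proof}, we apply Theorem \ref{thm:DL} on each interval $[0,j]$ and take diagonal subsequences. The rest of the proof is unchanged.
\end{proof}

\subsection{Proof of Endpoint Uniqueness}\label{sec:unique}
\begin{proof}[\textbf{Proof of Proposition \ref{prop:unique}}]
Let $h$ and $\bar f$ be the difference and the average of two such solutions. Then
\[
\Tr|h|\leq2Q^+(\bar f,|h|)+\bar fA[|h|]-|h|A[\bar f].
\]
Let $e=\int\lra{v}^2|h|\,dv$ and $y=\int e\,dx$. We use \eqref{eq:weak} and the identity
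\[
\lra{v'}^2+\lra{u'}^2+\lra{u}^2-\lra{v}^2=2\lra{u}^2
\]
to get
\[
y'\leq2\iiint|v-u|\lra{u}^2|h|(v)\bar f(u)\,dudvdx\lesssim\int R[\bar f]\,e\,dx .
\]
Since $e\leq2R[\bar f]$, H\"older's inequality gives, for every $p\geq1$,
\[
y'\lesssim y^{1-\frac1p}\big(2\n{R[\bar f]}_{p+1}^{p+1}\big)^{\frac1p}\leq Cp\,y^{1-\frac1p},
\]
where $C$ depends on the solutions but not on $p$. As $y(0)=0$, we obtain $y(t)\leq(Ct)^p$. Letting $p\to\infty$ shows that $y=0$ on $[0,1/C)$, and we iterate.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Ark88} L. Arkeryd. Existence theorems for certain kinetic equations and large data. \emph{Arch. Ration. Mech. Anal.}, 103:139--149, 1988.
\bibitem{BCP06} A. Biryuk, W. Craig, and V. Panferov. Strong solutions of the Boltzmann equation in one spatial dimension. \emph{C. R. Math. Acad. Sci. Paris}, 342:843--848, 2006.
\bibitem{Cer92} C. Cercignani. A remarkable estimate for the solutions of the Boltzmann equation. \emph{Appl. Math. Lett.}, 5(5):59--62, 1992.
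\bibitem{Cer05} C. Cercignani. Global weak solutions of the Boltzmann equation. \emph{J. Stat. Phys.}, 118:333--342, 2005.
\bibitem{CIP94} C. Cercignani, R. Illner, and M. Pulvirenti. \emph{The Mathematical Theory of Dilute Gases}. Springer, 1994.
\bibitem{CDP19} T. Chen, R. Denlinger, and N. Pavlovi\'c. Local well-posedness for Boltzmann's equation and the Boltzmann hierarchy via Wigner transform. \emph{Comm. Math. Phys.}, 368:427--465, 2019.
\bibitem{CGSZ26} X. Chen, Y. Guo, S. Shen, and Z. Zhang. Sharp $H_x^s$ ill-posedness of the hard-sphere Boltzmann equation. arXiv:2606.01331, 2026.
\bibitem{CH24} X. Chen and J. Holmer. Well/ill-posedness bifurcation for the Boltzmann equation with constant collision kernel. \emph{Ann. PDE}, 10, 2024.
\bibitem{CSZ26} X. Chen, S. Shen, and Z. Zhang. Sharp global stability for the hard-sphere Boltzmann equation near equilibrium. arXiv:2610.38759, 2026.
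\bibitem{DiB74} G. Di Blasio. Differentiability of spatially homogeneous solutions of the Boltzmann equation in the non Maxwellian case. \emph{Comm. Math. Phys.}, 38:331--340, 1974.
\bibitem{DL89} R. J. DiPerna and P.-L. Lions. On the Cauchy problem for Boltzmann equations: global existence and weak stability. \emph{Ann. of Math.}, 130:321--366, 1989.
\bibitem{DL91} R. J. DiPerna and P.-L. Lions. Global solutions of Boltzmann's equation and the entropy inequality. \emph{Arch. Ration. Mech. Anal.}, 114:47--55, 1991.
\bibitem{DHWY17} R. Duan, F. Huang, Y. Wang, and T. Yang. Global well-posedness of the Boltzmann equation with large amplitude initial data. \emph{Arch. Ration. Mech. Anal.}, 225:375--424, 2017.
\bibitem{GMM17} M. P. Gualdani, S. Mischler, and C. Mouhot. Factorization of non-symmetric operators and exponential $H$-theorem. \emph{M\'em. Soc. Math. Fr.}, 153, 2017.
\bibitem{Guo10} Y. Guo. Bounded solutions for the Boltzmann equation. \emph{Quart. Appl. Math.}, 68:143--148, 2010.
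\bibitem{KS78} S. Kaniel and M. Shinbrot. The Boltzmann equation. I. Uniqueness and local existence. \emph{Comm. Math. Phys.}, 58:65--84, 1978.
\bibitem{Lio94} P.-L. Lions. Compactness in Boltzmann's equation via Fourier integral operators and applications. II. \emph{J. Math. Kyoto Univ.}, 34:429--461, 1994.
\bibitem{OAI1} OpenAI. Nonuniqueness for the periodic hard-sphere Boltzmann equation. Preprint, github.com/openai/math, September 2026.
\bibitem{OAI2} OpenAI. Nonuniqueness with local conservation for the hard-sphere Boltzmann equation. Preprint, github.com/openai/math, October 2026.
\bibitem{Qi26} C. Qi. Boltzmann equation and hard sphere gas with singular initial data: well-posedness, kinetic limit, and weak stability. arXiv:2610.31570, 2026.
\bibitem{Uka74} S. Ukai. On the existence of global solutions of mixed problem for non-linear Boltzmann equation. \emph{Proc. Japan Acad.}, 50:179--184, 1974.
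\bibitem{Wen99} B. Wennberg. An example of nonuniqueness for solutions to the homogeneous Boltzmann equation. \emph{J. Stat. Phys.}, 95:469--477, 1999.
\bibitem{Wyn23} D. Wynter. Global well-posedness and large data estimates for the 1D Boltzmann equation. arXiv:2305.07626, 2023.
\bibitem{Yud63} V. I. Yudovich. Non-stationary flows of an ideal incompressible fluid. \emph{Zh. Vychisl. Mat. Mat. Fiz.}, 3:1032--1066, 1963.
\bibitem{Zhu26} Y. Zhu. Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one. arXiv:2612.02164, 2026.
\end{thebibliography}

\end{document}
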